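# Koszulness of smooth monomial projections of Veronese varieties is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The study of pinched Veronese rings was motivated by the question whether every quadratic toric ring with an isolated singularity is Koszul. We give a counterexample, a smooth rational monomial curve of degree 65. We then show that no algorithm decides which of these rings are Koszul, even for isomorphic monomial projections of Veronese varieties of a fixed positive dimension. We also determine all possible sets of characteristics in which a toric ring fails to be Koszul. Every recursively enumerable set of primes occurs.

## 1. Introduction

Let $K$ be a field. Call a standard graded $K$-algebra $R$ **$r$-linear** if $\operatorname{Tor}^R_i(K,K)_j=0$ for all $i\le r$ and $j\ne i$. Thus $R$ is quadratic if and only if it is 2-linear, and Koszul if and only if it is $r$-linear for all $r$.

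Let $V(n,d)=\{b\in\mathbb N^n:\sum b_i=d\}$. For $\Gamma\subseteq V(n,d)$, let $K[\Gamma]$ be the toric ring generated in degree one by the monomials with exponents in $\Gamma$. Write $k\Gamma$ for the $k$-fold sumset.

Following Vu [Vu], call $\Gamma$ **2-full** if $2\Gamma=V(n,2d)$. Then $K[\Gamma]$ agrees with the Veronese ring in all degrees at least 2. Hence $\operatorname{Proj}K[\Gamma]\cong\mathbb P^{n-1}$, and $\operatorname{Spec}K[\Gamma]$ is smooth away from its vertex. We identify $V(2,d)$ with the integer interval $[0,d]$.

### Previous results

Caviglia [Ca] proved that the pinched Veronese, given by $V(3,3)\setminus\{(1,1,1)\}$, is Koszul. This answered a question of Sturmfels. Caviglia describes that ring as the first test case of the following open question:

> Is every quadratic toric variety with an isolated singularity Koszul?

Caviglia–Conca [CC] and Tancer [Ta] extended his result. Vu [Vu] settled the removal of any one point from $V(n,d)$, and there too quadratic implies Koszul. To my knowledge the general question has remained open.

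Without the condition on singularities, quadratic non-Koszul toric rings were found by Roos–Sturmfels [RS] and Ohsugi–Hibi [OH]. More pathologies are known outside the toric setting:

- Roos [Ro] constructed non-Koszul algebras that are $r$-linear for arbitrarily large $r$.
- D'Alì–Venturello [DV] constructed algebras that fail to be Koszul at exactly a prescribed *finite* set of primes.
- Anick [An] proved undecidability results for general graded algebras by encoding Diophantine equations in their relations.

### New results

**Theorem A.** *Let $\Gamma\subseteq[0,65]$ consist of the multiples of 5 together with*
$$1,61;\qquad 2,12,17,27,32,62;\qquad 3,8,13,18,23,28,33,53,63;\qquad 64.$$
*Then $\Gamma$ is 2-full, so it defines a smooth rational curve in $\mathbb P^{31}$. Over every field, $K[\Gamma]$ is quadratic and not Koszul.*

The main theorem shows that no decidable criterion can replace quadraticity.

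**Theorem B.** *Fix $n\ge2$. From a Turing machine enumerating a set $S\subseteq\{0,1,2,\dots\}$, one can compute $d$ and a 2-full set $\Gamma\subseteq V(n,d)$ such that, for every field $K$:*

1. *$K[\Gamma]$ is quadratic;*
2. *$K[\Gamma]$ is Koszul if and only if no element of $S$ is zero in $K$.*

An algebra is *LG-quadratic* if it is the quotient, by a regular sequence of linear forms, of an algebra with a quadratic Gröbner basis. This includes all algebras with a quadratic Gröbner basis in some coordinates. Whether the pinched Veronese is LG-quadratic is still unknown [Be].

**Corollary C.** *Fix $n\geq 2$, and consider the 2-full sets $\Gamma\subseteq V(n,d)$, with $d$ arbitrary, whose rings are quadratic over every field.*

1. *Over any fixed field, it is undecidable whether $K[\Gamma]$ is Koszul. There is no computable function $r(d)$ such that $r(d)$-linearity implies Koszulness.*
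2. *The sets $\{\operatorname{char}K: K[\Gamma]\text{ is not Koszul}\}$ that occur are exactly the recursively enumerable sets of primes and the set of all characteristics. No other set occurs for any standard graded toric ring.*
3. *Some such $K[\Gamma]$ is Koszul in characteristic zero and in no positive characteristic. It is not LG-quadratic over any field, and its monoid has non-shellable intervals.*

Like the pinched Veronese, these rings are not normal. The results do not decide Bøgvad's conjecture on smooth projectively normal toric varieties.

The proof has two parts. Section 2 transfers the homological behaviour of certain finite-dimensional multigraded algebras to smooth monomial curves. Sections 3–5 encode a Turing machine in such an algebra. The use of a trivial extension and two commuting free algebras goes back to Löfwall–Roos [LR]. The new difficulty is that a toric ring has no coefficients to choose, so every relation must come from a coincidence among sums of lattice points. Section 6 treats $n>2$, and Section 7 concludes.

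We use standard facts on quadratic duality, Koszul complexes and Gröbner bases from [PP].

## 2. From finite algebras to smooth curves

Let $A,H$ be finite subsets of a lattice, with $H\subseteq A+A$. Define a commutative graded algebra $B(A,H)$, zero in degrees at least 3, as follows. It has basis $1$ in degree zero, $\xi_a$ $(a\in A)$ in degree one, and $\eta_h$ $(h\in H)$ in degree two. The product is
$$\xi_a\xi_{a'}=\begin{cases}\eta_{a+a'}&\text{if }a+a'\in H,\\0&\text{otherwise.}\end{cases}$$

**Theorem 2.1.** *Given $A,H$ and $n\ge2$, one can compute $d$ and a 2-full set $\Gamma\subseteq V(n,d)$ such that, for every field $K$ and every $r$, the ring $K[\Gamma]$ is $r$-linear if and only if $B(A,H)$ is.*

We prove this here for $n=2$, and in Section 6 for $n>2$.

### A transfer lemma

**Lemma 2.2.** *Let $R$ be standard graded. Let $C\subseteq R$ be a Koszul graded subalgebra such that $C_+$ is an ideal of $R$, and put $B=R/C_+$. Then $R$ is $r$-linear if and only if $B$ is.*

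*Proof.* The subspaces $C+R_{\le p}$, for $p\ge0$, form a multiplicative filtration of $R$. The associated graded algebra is
$$\operatorname{gr}R=K\oplus C_+\oplus B_+,\qquad C_+B_+=0,$$
the fibre product of $C$ and $B$ over $K$. Write $\operatorname{Ext}_R$ for $\operatorname{Ext}_R(K,K)$. The Ext algebra of a fibre product is the free product of the Ext algebras [PP, Ch. 3, §1]. So the filtered cobar complex of $R$ gives a multiplicative spectral sequence
$$\operatorname{Ext}_C*\operatorname{Ext}_B\ \Longrightarrow\ \operatorname{Ext}_R,$$
which is finite in each internal degree.

The surjection $R\to B$ makes the cobar complex of $B$ a subcomplex of that of $R$. Hence all classes of $\operatorname{Ext}_B$ are permanent cycles. The algebra $\operatorname{Ext}_C$ is generated in bidegree $(1,1)$, and these generators are permanent cycles for degree reasons. The differentials are derivations, so they all vanish.

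Thus $\operatorname{Ext}_R$ has the same bigraded dimensions as $\operatorname{Ext}_C*\operatorname{Ext}_B$. Since $\operatorname{Ext}_C$ lies on the diagonal, the lemma follows. ∎

### The curve

Choose a homomorphism from the lattice to $\mathbb Z$ that is injective on $A+A$. Translate the image of $A$ by a large integer $\kappa$, and that of $H$ by $2\kappa$. This does not change $B(A,H)$. We may therefore assume
$$A,H\subseteq[1,N-2],\qquad A\cap H=\varnothing,\qquad N\geq 3.$$
Put $d=5N$ and
$$\begin{aligned}
U_0&=\{0,5,\dots,d\},\qquad U_1=\{1,d-4\},\qquad U_2=\{2,d-3\},\\
U_3&=\{5p+3:0\le p\le N-1,\ p\notin H\},\qquad U_4=\{d-1\},\\
U&=U_0\cup\dots\cup U_4,\qquad \Gamma=U\cup\{5a+2:a\in A\}.
\end{aligned}$$

**Lemma 2.3.** *We have*
$$U+\Gamma=2U=[0,2d]\setminus\{5h+4:h\in H\},\qquad 2\Gamma=[0,2d],$$
*and $kU=[0,kd]$ for $k\ge3$.*

*Proof.* The set $U+U_0$ contains every integer in $[0,2d]$ except the numbers $5p+4$ with $0\le p\le N-2$. By considering residues modulo 5, the only expressions of such a number as a sum of two elements of $\Gamma$ are:

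- $1+(5p+3)$, when $p\notin H$;
- $(5a+2)+(5a'+2)$, with $a,a'\in A\cup\{0\}$ and $a+a'=p$.

If $p\in H$, an expression of the second kind exists. Every such expression has $a,a'\in A$, since $H$ is disjoint from $A\cup\{0\}$. This proves the statements about sums of two elements. The last statement follows from $2U+\{0,1,d\}=[0,3d]$ and induction. ∎

Consequently $K[U]_+$ is an ideal of $K[\Gamma]$, with quotient $B(A,H)$. By Lemma 2.2, it remains to show that $K[U]$ is Koszul.

We use the following criterion. Fix a monomial order on the polynomial ring presenting a toric ring. A *fibre* is the set of all monomials with a given image. Call a monomial *reduced* if each of its quadratic divisors is least in its fibre. The least monomial of any fibre is reduced. So if every fibre has at most one reduced monomial, the toric ideal has a quadratic Gröbner basis, and the ring is Koszul.

**Lemma 2.4.** *The ideal of $K[U]$ has a quadratic Gröbner basis.*

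*Proof.* Regard monomials as multisets of elements of $U$. Compare monomials of equal degree successively by:

1. the number of factors outside $U_0$;
2. the sum of $\sqrt u$ over the factors $u\in U_0$;
3. the number of factors equal to 2.

Break ties by any monomial order. The least quadratic monomial with sum $\lambda\in 2U$ is then as follows.

- If $5\mid\lambda$, it has two factors in $U_0$, one of which is $0$ or $d$. This uses strict concavity of the square root.
- If $\lambda\equiv4\pmod 5$ and $\lambda<d-1$, it is $\{1,\lambda-1\}$.
- In the remaining cases, let $\lambda\equiv j\pmod5$ with $1\le j\le4$. It is $\{v,\lambda-v\}$, where $v$ is the largest element of $U_j$ not exceeding $\lambda$.

Consider a reduced monomial of given degree and sum $\lambda$. At most one of its factors in $U_0$ differs from $0$ and $d$, so these factors are determined by their number and sum. Any two factors outside $U_0$ must be $1$ and some $v\in U_3$ with $v<d-2$. So there are three cases.

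*No factor outside $U_0$.* Then $5\mid\lambda$.

*One factor $v\in U_j$, $j\ne0$.* We claim that $v$ is the largest element of $U_j$ not exceeding $\lambda$. This is clear if $v=\max U_j$. Otherwise let $v^+$ be the next element of $U_j$. Every factor $u\in U_0$ satisfies $v+u<v^+<d$. Hence none equals $d$, at most one is nonzero, and $\lambda<v^+$. Note that if $j=4$, then $\lambda\ge d-1$.

*Two factors, $1$ and $v\in U_3$.* The same argument gives $v\le\lambda-1<v^+\le d-2$. Thus $\lambda\equiv4\pmod5$ and $\lambda<d-1$, and $\lambda$ determines $v$.

So $\lambda$ determines the case and the factors outside $U_0$. Together with the degree, it determines the monomial. ∎

This proves Theorem 2.1 for $n=2$.

## 3. Linear equations and the proof of Theorem A

Let $L,H_0$ be finite subsets of a lattice $\Lambda$ such that $H_0\subseteq L+L$ and $B_0=B(L,H_0)$ is Koszul. Its quadratic dual is
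$$E=K\langle e_l:l\in L\rangle\Big/\Big(\sum_{l+l'=h}e_le_{l'}\ :\ h\in H_0\Big),\tag{1}$$
where the sums are over ordered pairs.

Let $Q,Z\subseteq\Lambda$ be finite, with $Z\subseteq Q-L$. Consider the following system in unknowns $f_z\in E$, $z\in Z$:
$$\sum_{l\in L,\ q-l\in Z}f_{q-l}\,e_l=0\qquad(q\in Q).\tag{2}$$
In $\Lambda\times\mathbb Z$, put
$$A=(L\times\{0\})\cup((-Q)\times\{1\}),\qquad H=(H_0\times\{0\})\cup((-Z)\times\{1\}).$$

**Lemma 3.1.** *The algebra $B(A,H)$ is $r$-linear if and only if (2) has no nonzero homogeneous solution of degree less than $r$.*

*Proof.* The algebra $B=B(A,H)$ is the trivial extension $B_0\ltimes M$. Here $M=M_1\oplus M_2$ has bases indexed by $Q$ and $Z$. The generator $\xi_l$ sends the basis vector $q$ to $q-l$ if $q-l\in Z$, and to zero otherwise.

Tensor $M$ with the Koszul resolution $B_0\otimes E_\bullet^*$ of $K$. This shows that $\operatorname{Tor}^{B_0}_i(M,K)$ lies in degrees $i+1$ and $i+2$. Its part of degree $i+2$ is the cokernel of
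$$M_1\otimes E_{i+1}^*\longrightarrow M_2\otimes E_i^*.$$
The dual of this cokernel is the space of solutions of (2) of degree $i$.

Now apply Gulliksen's formula [Gu] for the bigraded Poincaré series of a trivial extension, in which $t$ records homological degree:
$$P^B_K=\frac{P^{B_0}_K}{1-tP^{B_0}_M}.\qquad ∎$$

**Proof of Theorem A.** The set $\Gamma$ is that of Section 2 for
$$A=\{2,3,5,6\},\qquad H=\{7,8,9,11\},\qquad N=13.$$
The algebra $B(A,H)$ is a trivial extension as in Lemma 3.1. The base is $B_0=K[x,y]/(x^2,y^2)$, with $x=\xi_5$ and $y=\xi_6$, and $M$ is generated by $\xi_2,\xi_3$. Using the same letters for the dual generators, $E=K\langle x,y\rangle/(xy+yx)$, and (2) reads
$$f_7x+f_8y=0,\qquad f_8x+f_9y=0.$$
Its solutions are $(f_7,f_8,f_9)=g\cdot(-y^2,xy,x^2)$ with $g\in E$. The first nonzero solution has degree 2. Hence $B(A,H)$ is 2-linear but not 3-linear. By Theorem 2.1, so is $K[\Gamma]$. ∎

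## 4. From Turing machines to linear equations

Put the machine enumerating $S$ in the following standard form. It is deterministic, starts in the first cell of a blank one-way infinite tape, and runs forever. Whenever it is in a distinguished *print* state, it outputs the number of symbols $\star$ on its tape. The set of outputs is $S$. If the initial configuration is at time 1, the configuration at time $\ell$ fits in the first $\ell$ cells.

**Lemma 4.1.** *One can compute a finite alphabet $\Sigma$, integer $m\times m$ matrices $T_{ab}$ $(a,b\in\Sigma)$, an integer row vector $\alpha$ and an integer column vector $\beta$ with the following property. For $u,v\in\Sigma^\ell$, put $T_{uv}=T_{u_1v_1}\cdots T_{u_\ell v_\ell}$, and let $\Theta_\ell$ be the matrix $(\alpha T_{uv}\beta)_{u,v\in\Sigma^\ell}$. Then*
$$\{|\det\Theta_\ell|:\ell\ge0\}=S\cup\{1\}.$$

*Proof.* A letter of $\Sigma$ records a tape symbol, an optional head with its state, and an optional mark, which is either a clock or a flag. For a configuration $c$ on $\ell$ cells, let $[c,j]$ be its word with a clock in cell $j$, and $[c;j]$ its word with a flag in cell $j$. For $\ell\ge1$, let $s_\ell$ be the initial configuration with a clock in cell 1.

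Define a directed graph on $\Sigma^\ell$ with these edges:

- $[c,j]\to[c',j+1]$, if $j<\ell$ and the successor $c'$ of $c$ fits in $\ell$ cells;
- $[c,\ell]\to s_\ell$, if $c$ is not in the print state;
- $[c,\ell]\to[c;j]$, if $c$ is in the print state and cell $j$ contains $\star$;
- $[c;j]\to s_\ell$.

Every cycle passes through $s_\ell$. The number of cycles is $k$ if the machine prints $k$ at time $\ell$, and is 1 if it does not print then.

Let $\Theta_\ell$ be the identity matrix, minus the adjacency matrix, minus the matrix unit at $(s_\ell,s_\ell)$. The nonzero terms in the permutation expansion of $\det\Theta_\ell$ correspond to the cycles, and each equals $-1$. Also $\Theta_0=(1)$. This gives the stated determinants.

Each of the three relations $u=v$, $u\to v$ and $u=v=s_\ell$ is recognized by a finite automaton reading the pairs $(u_i,v_i)$. For the second relation, this holds because a machine step and a clock step change only adjacent cells. The indicator function of a deterministic automaton has the form $\alpha T_{uv}\beta$, where the $T_{ab}$ are its transition matrices. Take the direct sum of these three representations, with signs $+,-,-$. ∎

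Let $F$ be the tensor product over $K$ of two free associative algebras. They have *left generators* $a^L$ and *right generators* $a^R$, for $a\in\Sigma\cup\{\#\}$, where $\#$ is a new symbol. Thus left generators commute with right generators.

Consider the following system in an unknown $g\in F$ and unknown row vectors $g_a\in F^m$:
$$\sum_{a\in\Sigma\cup\{\#\}}g_a\,a^R=g\,\#^L\alpha+\sum_{a,b\in\Sigma}g_aT_{ab}\,b^L,\qquad g_\#\beta\,\#^L=0.\tag{3}$$

**Lemma 4.2.** *System (3) has a nonzero solution if and only if some element of $S$ is zero in $K$.*

*Proof.* Write a monomial of $F$ as $(p\mid r)$, where $p$ is its left word and $r$ is its right word reversed. Let $\partial_a$ send $(p\mid ar)$ to $(p\mid r)$ and kill all other monomials. The operator
$$Df=\sum_{a,b\in\Sigma}(\partial_af)T_{ab}\,b^L$$
on $F^m$ is locally nilpotent.

Put $f=\sum_a g_aa^R$, so that $g_a=\partial_af$. A solution of (3) is determined by $g$, because
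$$f=\sum_{k\ge0}D^k(g\,\#^L\alpha).$$
An element $g$ gives a solution exactly when this $f$ has no term with empty right word and satisfies $(\partial_\#f)\beta=0$.

Write uniquely $g=\sum\gamma_{p,\rho}(u)\,(p\mid u\rho)$, where $u\in\Sigma^*$ and $\rho$ is empty or begins with $\#$. The terms of $f$ whose right word is empty or begins with $\#$ are the $(p\#v\mid\rho)$ with $v\in\Sigma^*$. The word $p\#v$ determines $p$ and $v$, so the coefficient of such a term is
$$\sum_{|u|=|v|}\gamma_{p,\rho}(u)\,\alpha T_{uv}.$$
This vector must vanish when $\rho$ is empty, and its product with $\beta$ must vanish otherwise. In both cases, the restriction of $\gamma_{p,\rho}$ to $\Sigma^\ell$ lies in the left kernel of $\Theta_\ell$. So $g=0$ if every $\Theta_\ell$ is invertible over $K$.

Conversely, a nonzero left kernel vector of $\Theta_\ell$ gives a solution with $p$ empty and $\rho=\#$. Now apply Lemma 4.1. ∎

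Call a finite system over $F$ **elementary** if each equation has one of two forms:

- an *addition* $t=t'+t''$, where $t'$ and $t''$ are distinct variables;
- a *shift* $tb+t'a=0$, where $a$ is a left generator and $b$ is a right generator.

By comparing monomials, a shift holds if and only if
$$t=ga,\qquad t'=-gb\tag{4}$$
for some $g$, which is then unique.

**Lemma 4.3.** *One can compute an elementary system whose solution space is isomorphic to that of (3) over every field.*

*Proof.* Denote the scalar unknowns of (3) by $g_i$. Introduce a variable $t_{i,c}$ for each $i$ and each generator $c$ of $F$. Impose $t_{i,a}b+t_{i,b}a=0$ for all left $a$ and right $b$. By (4), this says that $t_{i,a}=g_ia$ and $t_{i,b}=-g_ib$ for a unique $g_i$, independent of $a$ and $b$.

Every equation of (3) now equates two sums of variables, with repetitions allowed. By adding a variable to both sides, we may assume neither sum is empty. Introduce a variable $t_0$ and force it to be zero by an equation $t=t+t_0$. Compute each sum by successive additions starting from $t_0$, with a new variable for each partial sum. Equate the two totals $s,s'$ by $s=s'+t_0$. ∎

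## 5. Realizing an elementary system by lattice points

**Proposition 5.1.** *From an elementary system one can compute $A,H$ such that, over every field, $B(A,H)$ is quadratic, and is Koszul if and only if the system has no nonzero solution in $F$.*

We construct data $\Lambda,L,H_0,Q,Z$ for Lemma 3.1.

### 5.1. The algebra $E$

Introduce distinct symbols, called *markers*:

- for each variable $t$, a left marker $x_t$ and a right marker $y_t$;
- for each addition, its own left markers $x,\tilde x$ and right marker $y$;
- for each shift, its own left marker $x$ and right marker $y$.

Let $\Lambda$ be the free abelian group on the markers and the generators of $F$. For a generator $c$ of $F$, write $\bar c=-c\in\Lambda$.

Let $X$ consist of the left markers and all $a,\bar a$ with $a$ a left generator. Define $Y$ in the same way on the right. Let $W$ consist of the vectors $w=2x-\tilde x$, one for each addition. Put
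$$L=X\cup Y\cup W,\qquad H_0=(X+Y)\cup\{2x:(x,\tilde x,y)\text{ belongs to an addition}\}.$$

An element of $X+Y$ has only one expression as an unordered sum of two elements of $L$. For an addition, the only expressions of $2x$ are $x+x$ and $\tilde x+w$. Writing $l$ for $e_l$, the algebra (1) therefore has the relations
$$xy=-yx\quad(x\in X,\ y\in Y),\qquad \tilde xw=-w\tilde x-x^2\quad\text{(one for each addition)}.\tag{5}$$

Use a degree-lexicographic order in which the letters $\tilde x$ are largest, followed by the rest of $X$. The leading words of (5) are $xy$ and $\tilde xw$. Each begins in $X$ and ends outside $X$, so there are no overlaps. Thus (5) is a Gröbner basis, $E$ is Koszul, and its quadratic dual vanishes in degree 3 [PP, Ch. 4]. That dual is therefore $B_0=B(L,H_0)$. In particular, $B_0$ is Koszul.

The normal words form a basis of $E$. They are exactly the words $pvu$, where $p$ is empty or a normal word ending in $W$, $v$ is any word in $Y$, and $u$ is any word in $X$. Right multiplication by a letter of $X$ appends it to $u$. Right multiplication by a letter of $Y$ appends it to $v$, with sign $(-1)^{|u|}$. This has three consequences.

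**(E1)** Right multiplication by a letter of $X\cup Y$ is injective. Also $Ex\cap Ex'=0$ for distinct $x,x'\in X$.

**(E2)** Let each generator $c$ of $F$ act by right multiplication by $c\bar c$. Then $E$ is a nonzero free right $F$-module.

Indeed, the left and right blocks $c\bar c$ commute because they have even length. A basis consists of the words $pvu$ in which neither $v$ nor $u$ ends in such a block.

**(E3)** For $x\in X$ and $y\in Y$, the solutions of $f_jy+f_{j+1}x=0$ $(0\le j<k)$ are
$$f_j=(-1)^{j(j-1)/2}\,g\,x^{k-j}y^j\qquad(g\in E).$$

Substitution shows that these are solutions. Conversely, the equations imply $f_0y^k=\pm f_kx^k$. The normal form then gives $f_0\in Ex^k$, and $f_0$ determines the other $f_j$ by (E1).

### 5.2. The sets $Q$ and $Z$

Join the following pairs of markers by *wires*:

- $(x_t,y_t)$, for each variable $t$;
- $(x_t,y)$, $(x,y_{t'})$ and $(\tilde x,y_{t''})$, for each addition $t=t'+t''$;
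- $(x_t,y)$ and $(x,y_{t'})$, for each shift $tb+t'a=0$.

Put $2\mu$ in $Z$ for every marker $\mu$. The other elements of $Z$, and all elements of $Q$, are given by this table.

| For each | Elements of $Z$ | Elements of $Q$ |
|---|---|---|
| wire $(x,y)$ | $x+y$ | $2x+y,\ x+2y$ |
| addition | $x+y,\ \tilde x+y,\ w+y$ | $2\tilde x+y,\ x+2y,\ 2x+y$ |
| shift | $3x+b,\ 3y+a$, and $(4-j)x+jy$ for $0\le j\le4$ | $3x,\ 4x+b,\ 3y,\ 4y+a$, and $(5-j)x+jy$ for $1\le j\le4$ |

The listed elements of $Z$ are distinct, as are those of $Q$. To write down (2), we must find every equality $q=z+l$ with $q\in Q$, $z\in Z$ and $l\in L$.

*Case 1: $l=\pm c$ for a generator $c$ of $F$.* Then $q$ and $z$ have the same marker coordinates. The only possibilities are
$$3x=(3x+b)+\bar b,\qquad 4x+b=(4x)+b$$
in a shift, and their analogues for $y$ and $a$.

*Case 2: $l=w=2x-\tilde x$.* Every element of $Z$ has nonnegative $x$-coordinate, so $q$ is $2x+y$ or $2x+y_{t'}$. The first gives $z=\tilde x+y$. The second would give $\tilde x+y_{t'}$, which is not in $Z$ because $t'\ne t''$.

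*Case 3: $l$ is a marker.* If $l$ occurs in $q$, the table shows that $q-l\in Z$. Otherwise $z$ has a negative marker coordinate. This forces $z=w+y$, $l=\tilde x$ and $q=2x+y$ in some addition.

Every element of $Z$ appears in one of these equalities, so $Z\subseteq Q-L$.

### 5.3. Solving system (2)

Below, subscripts of $f$ are computed in $\Lambda$, and products are computed in $E$.

**Wires.** The equations of a wire are (E3) with $k=2$. Their solutions are
$$f_{2x}=gx^2,\qquad f_{x+y}=gxy,\qquad f_{2y}=-gy^2.$$
Every marker lies on a wire. So there are unique elements $G_\mu\in E$ with $f_{2x}=G_xx^2$ for left markers and $f_{2y}=-G_yy^2$ for right markers. A wire then imposes exactly $G_x=G_y$.

**Additions.** The three equations are
$$f_{2\tilde x}\,y+f_{\tilde x+y}\,\tilde x=0,\qquad f_{x+y}\,y+f_{2y}\,x=0,$$
$$f_{2x}\,y+f_{x+y}\,x+f_{\tilde x+y}\,w+f_{w+y}\,\tilde x=0.$$
The first two are equivalent to $f_{\tilde x+y}=-G_{\tilde x}y\tilde x$ and $f_{x+y}=G_yxy$. By (5), the third becomes
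$$(G_x+G_{\tilde x}-G_y)\,yx^2+(G_{\tilde x}\,yw+f_{w+y})\,\tilde x=0.$$
By (E1), this determines $f_{w+y}$ and imposes exactly $G_y=G_x+G_{\tilde x}$.

**Shifts.** The equations indexed by $(5-j)x+jy$ are (E3) with $k=4$. Their solutions are parametrized by $g\in E$, with $f_{4x}=gx^4$ and $f_{4y}=gy^4$. The equations indexed by $4x+b$ and $3x$ are
$$f_{3x+b}\,x+f_{4x}\,b=0,\qquad f_{2x}\,x+f_{3x+b}\,\bar b=0.$$
They are equivalent to $f_{3x+b}=-gbx^3$ and $f_{2x}=-gb\bar bx^2$. Symmetrically, $f_{3y+a}=-gay^3$ and $f_{2y}=-ga\bar ay^2$. Thus a shift imposes exactly that
$$G_y=g\,a\bar a,\qquad G_x=-g\,b\bar b$$
for some $g$, which is unique. This is condition (4) in the free $F$-module $E$.

**Proof of Proposition 5.1.** By these computations, setting $t=G_{x_t}$ identifies the solutions of (2) with the solutions of the elementary system in the right $F$-module $E$. By (E2), there is a nonzero solution in $E$ if and only if there is one in $F$.

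A nonzero solution of (2) has some $f_{2\mu}=\pm G_\mu\mu^2\ne0$. So there is none of degree 0 or 1. Lemma 3.1 now gives both assertions. ∎

## 6. Higher dimensions

We prove Theorem 2.1 for $n\ge3$. Keep $d,U,U_0,\Gamma$ from Section 2. Write $b\in V(n,d)$ as $(v,p)$, where
$$v=(b_1+b_2,b_3,\dots,b_n)\in V(n-1,d),\qquad p=b_2\in[0,v_1].$$
Put $o=(d,0,\dots,0)\in V(n-1,d)$, and define
$$U'=\{(v,p):v\ne o\text{ or }p\in U\},\qquad \Gamma'=\{(v,p):v\ne o\text{ or }p\in\Gamma\}.$$

Call $b_3+\dots+b_n$ the *tail* of $b$. Every $b\in V(n,kd)$ with positive tail lies in $kU'$. This is clear for $k=1$, and for $k\geq 2$ we use induction. If the tail is at least 2, split off an element of $V(n,d)$ so that both parts have positive tail. If the tail is 1, then $b_1\ge d$ or $b_2\ge d$, and we split off $(o,0)$ or $(o,d)$.

Together with Lemma 2.3, this shows that $\Gamma'$ is 2-full and that $K[U']_+$ is an ideal of $K[\Gamma']$ with quotient $B(A,H)$. By Lemma 2.2, it suffices to find a quadratic Gröbner basis for $K[U']$.

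By Sturmfels' sorting theorem [St, Theorem 14.2], $K[V(n-1,d)]$ has a quadratic Gröbner basis for an order whose standard quadratic monomials $\{v,v'\}$ satisfy $|v_i-v'_i|\le1$ for all $i$. Choose an injection $\rho:V(n-1,d)\to\mathbb N$ that is largest at $o$. Call a factor $(o,p)$ with $p\notin U_0$ *exceptional*. Compare monomials of equal degree successively by:

1. the monomial formed by their $v$'s, in the sorting order;
2. the number of exceptional factors;
3. the sum of $\rho(v)p$ over all factors;
4. the sum of $\sqrt p$ over the non-exceptional factors;
5. the number of factors $(o,2)$.

Break ties by any monomial order.

Every quadratic fibre contains a monomial lying over the standard pair $\{v,v'\}$. This needs checking only when $v\ne o=v'$. Then $v_1=d-1$, and $[0,d-1]+\{0,d\}=[0,2d-1]$. Hence a least quadratic monomial $\{(v,p),(v',p')\}$ has $\{v,v'\}$ standard, and satisfies the following.

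- If $v=v'=o$, it is as in Lemma 2.4.
- If $v=v'\ne o$, then $p$ or $p'$ lies in $\{0,v_1\}$.
- If $\rho(v)<\rho(v')$ and $v'\ne o$, then $p=v_1$ or $p'=0$.
- If $v\ne o=v'$, then $v_1=d-1$ and $p'\in U_0$, and either $p\ge d-5$ or $p'=0$.

Take a reduced monomial in a given fibre. Its $v$'s form a standard monomial, so they are determined. If they all equal $o$, the proof of Lemma 2.4 gives uniqueness.

Otherwise, list the factors with $v\ne o$ by increasing $\rho(v)$, and for equal $v$ by decreasing $p$. Once a factor has $p<v_1$, all later ones have $p=0$. So these factors are determined by the sum $\sigma$ of their $p$'s. Let $\sigma_{\max}$ be the sum of their $v_1$'s. The factors over $o$ have $p\in U_0$, and are determined by the sum $\tau$ of their $p$'s.

The fibre determines $\lambda=\sigma+\tau$. Suppose $\tau>0$. Then each listed factor has $v_1=d-1$ and $p\ge d-5>0$. So all but the last have $p=v_1$, and $\sigma>\sigma_{\max}-5$. In every case, therefore, $\tau$ is the least nonnegative multiple of 5 with $\lambda-\tau\le\sigma_{\max}$.

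The reduced monomial is thus unique, and Theorem 2.1 is proved. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Lemmas 4.1–4.3 give an elementary system that has a nonzero solution exactly when some element of $S$ is zero in $K$. Apply Proposition 5.1 and then Theorem 2.1. Every step is effective and independent of $K$. ∎

**Proof of Corollary C.**

(1) Given a Turing machine, enumerate $S=\{0\}$ if it halts and $S=\varnothing$ otherwise. The resulting ring is Koszul exactly when the machine does not halt. For a given $r$, one can decide $r$-linearity by computing $r$ steps of a resolution over the prime field. So a computable bound $r(d)$ would decide the halting problem.

(2) Theorem B realizes every recursively enumerable set of primes, and $S=\{0\}$ gives all characteristics.

Conversely, take any standard graded toric ring. In each internal degree, its normalized bar complex is obtained by tensoring $K$ with a computable finite complex of finitely generated free abelian groups. Hence the primes at which it is not Koszul are recursively enumerable. By the universal coefficient theorem, failure in characteristic zero implies failure in every characteristic.

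(3) Take $S$ to be the set of all primes. A graded affine monoid ring is Koszul over $K$ if and only if all intervals of the monoid are Cohen–Macaulay over $K$ [PRS]. Shellable intervals are Cohen–Macaulay over every field, so some interval here is not shellable.

LG-quadratic algebras are Koszul, so it remains to consider $\operatorname{char}K=0$. Suppose $K[\Gamma]\cong R'/(l_1,\dots,l_c)$, where $R'$ has a monic quadratic Gröbner basis and the $l_i$ form a regular sequence of linear forms. The basis, its S-pair reductions, the $l_i$ and the isomorphism are all defined over a finitely generated subring of $K$. Reduce modulo a maximal ideal of that subring. The residue field $k$ is finite.

The algebra $R'_k$ has the same initial ideal as $R'$, so it is Koszul and has the same Hilbert series. The Hilbert series of its quotient $k[\Gamma]$ is still $(1-t)^c$ times that of $R'_k$. Hence the $l_i$ remain a regular sequence, and $k[\Gamma]$ is Koszul. This contradicts the choice of $S$. ∎
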